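\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{nota}[prop]{Notation}

\newcommand{\A}{\mathbb A}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\rG}{\mathrm G}
\newcommand{\rT}{\mathrm T}
\newcommand{\rU}{\mathrm U}
\newcommand{\rB}{\mathrm B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\zZ}{\mathcal Z}
\newcommand{\mo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
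\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Eff}{\Lambda_{\rm eff}}

\begin{document}

\title[Height zeta functions]{Height zeta functions of\\ equivariant compactifications of\\ vector-by-torus groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the meromorphic continuation of height zeta functions, and the Batyrev--Manin conjecture with a power saving, for all polarizations of split equivariant compactifications of extensions of tori by vector groups and of their homogeneous spaces with connected stabilizers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
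\tableofcontents

\section*{Introduction}

Let $X$ be a smooth projective variety over a number field $F$ and $L$ a big line bundle on $X$. Give $L$ a smooth adelic metrization and let $H$ be the resulting height. Suppose that a linear algebraic group acts on $X$ with a dense orbit $X^\circ$. We study
$$
N(B):=\#\{x\in X^\circ(F)\mid H(x)\le B\},\qquad
\zZ(s):=\sum_{x\in X^\circ(F)}H(x)^{-s}.
$$
Let $a=a(L)$ be the least real number such that $aL+K_X$ lies in the pseudo-effective cone $\Eff(X)$, and $b=b(L)$ the codimension of the smallest face containing this class. The analytic form of the conjectures of Manin and Batyrev \cite{FMT}, \cite{BM} is the following property.

\medskip

\noindent
{\bf (Z)} {\em The series $\zZ(s)$ converges for $\Re(s)>a$. For some $\delta>0$ the function $(s-a)^b\zZ(s)$ extends holomorphically to $\Re(s)>a-\delta$, with polynomial growth in vertical strips, and its value at $s=a$ is positive.}

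\medskip

\noindent
By a Tauberian theorem \cite[Appendix A]{CLT01}, property (Z) implies that
\begin{equation}
\label{eqn:count}
N(B)=B^aP(\log B)+O(B^{a-\delta'}),
\end{equation}
where $\delta'>0$ and $P$ is a polynomial of degree $b-1$. For $L=-K_X$ the leading coefficient of $P$ was predicted by Peyre \cite{peyre}.

Meromorphic continuations of this kind are known for flag varieties \cite{FMT}, toric varieties \cite{BT}, \cite{CLT01}, compactifications of vector groups \cite{CLT} and wonderful compactifications \cite{STT}. Shalika and Tschinkel \cite{ST} obtained one for the anticanonical height on bi-equivariant compactifications of unipotent groups. All of these group compactifications carry actions on both sides.

One-sided compactifications of semi-direct products of tori and additive groups were considered by Tanimoto and Tschinkel \cite{TT}. They isolated the main term of the spectral expansion, and controlled the other terms for the $ax+b$ group, under restrictions on the boundary. Wang \cite{W} proved Manin's asymptotic for sufficiently split compactifications of this group over $\Q$. Recently, Takloo-Bighash, Tanimoto and Tschinkel \cite[Theorem 1]{TTT} determined the leading term of $N(B)$ for $L=-K_X$ and all connected solvable groups, assuming strict normal crossings unless the group is a torus or unipotent. That theorem gives neither an error term nor a continuation of $\zZ(s)$.

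In this paper we prove (Z) for semi-direct products of a split torus and a vector group, with arbitrary ranks and weights. Let $\rG=\rT\ltimes\rU$ be a connected solvable group acting on $X$, with $\rT$ a torus, $\rU$ unipotent and $\dim X>0$. We call $(\rG,X)$ {\em split} if
\begin{itemize}
\item $\rT$ is split;
\item there is a dense orbit $X^\circ$, containing a rational point with connected stabilizer;
\item the components of $X\setminus X^\circ$ are geometrically irreducible.
\end{itemize}
Every action with a dense orbit and connected generic stabilizer becomes split over a finite extension. The boundary need not have normal crossings.

\begin{Theo}
\label{thm:main}
Let $(\rG,X)$ be split, with $\rU$ commutative. Then {\rm (Z)} and \eqref{eqn:count} hold for every big line bundle $L$ and every smooth adelic metrization. For $L=-K_X$ the leading coefficient of $P$ is Peyre's constant.
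\end{Theo}

This follows from a result on arbitrary solvable groups. The bundle $L$ has a unique $\rU$-linearization. For $u\in\rU(\A)$ and $x\in X(F)$ put
\begin{equation}
\label{eqn:twist}
H(u;x):=\prod_v\|u_v\sigma\|_v^{-1},\qquad 0\neq\sigma\in L_x(F).
\end{equation}
Let $\psi$ be the standard character of $\A/F$. Each homomorphism $\ell:\rU\to\mathbb G_a$ defines a Fourier coefficient
$$
\zZ_\ell(s):=\int_{\rU(\A)/\rU(F)}\ \sum_{x\in X^\circ(F)}H(u;x)^{-s}\,\psi(\ell(u))\,du .
$$

\begin{Theo}
\label{thm:abelian}
Let $(\rG,X)$ be split and $L$ big. There is a $\delta>0$ such that all functions $(s-a)^b\zZ_\ell(s)$ are holomorphic for $\Re(s)>a-\delta$, and bounded polynomially in $s$ and $\ell$ in vertical strips. If $L=-K_X$ and $\ell\ne0$, they vanish at $s=a$.
\end{Theo}

Automorphic functions on $\SL_n$ can be reconstructed from such coefficients, by the expansion of Piatetski-Shapiro \cite{PS} and Shalika \cite{Sh}. This gives a second application. For earlier asymptotic formulas on spherical varieties see \cite{BBDG} and \cite{TTT}.

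\begin{Theo}
\label{thm:spherical}
Let $X$ be a smooth projective spherical variety of positive dimension, under a reductive group whose geometric simple factors are of type $\mathsf A$. Assume that the generic stabilizer in a Borel subgroup is connected. Then, over every number field containing a certain finite extension of $F$, property {\rm (Z)} holds on the open orbit of the reductive group, for all big $L$. If $L=-K_X$ is nef, the leading constant is Peyre's.
\end{Theo}

We do not prove (Z) for general solvable groups. If $\rU$ is not commutative, its infinite-dimensional representations lead to sums for which we have no power saving. In particular, our results do not contain the theorem of \cite{ST}. Nonsplit tori are also beyond the method.

\

Here is an outline of the proof. Section~\ref{sect:geom} describes the boundary components $D_\al$. In Section~\ref{sect:local} we unfold $\zZ_\ell$ into a sum over $t\in\rT(F)$ and compute the local integrals. Some components produce cancellation in these integrals, as in \cite{CLT}. Others produce a factor of absolute value one which depends on $t$, so that $\zZ_\ell$ is not an Euler product. Writing $t$ as a monomial in integers $d_\al$, one for each $D_\al$, we are led to sums such as
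$$
\sum_{x,y,z\,\asymp\, D}\exp 2\pi i\left(\frac{x^{2k}\,\bar y^{k}}{z^k}+\frac{y^{2k}\,\bar z^{k}}{x^k}+\frac{z^{2k}\,\bar x^{k}}{y^k}\right),
$$
where bars denote modular inverses and $k$ is arbitrary. The variables are much shorter than the moduli, and every term involves all of them. The bounds for bilinear and trilinear forms with Kloosterman fractions in \cite{DFI}, \cite{Pa} do not apply. When $\dim\rU=1$ there is a single monomial, and one can combine reciprocity with Weyl's inequality in the variables of its numerator; this idea is due to Wang \cite{W}. In general the phase is not polynomial in any variable.

The new ingredient is Proposition~\ref{prop:key}. After differencing, a large sum forces a Kloosterman fraction $G(x)$ to satisfy approximate linear relations among its shifts. We produce such relations at several scales and convolve them. Since $x^rG(x)$ is a polynomial for some $r$, the Leibniz rule yields a recurrence for the errors, which gains a factor $x^{-1}$ at each step. After finitely many steps the relation is exact, and partial fractions give a contradiction.

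This saves a power when all $d_\al$ lie between $Y$ and $Y^K$, for any fixed $K$. In Section~\ref{sect:series} we deduce the meromorphic continuation by induction on the number of variables and the three lines theorem. The lower order terms of $P$, to which infinitely many $\ell$ may contribute, never have to be computed. Theorems~\ref{thm:main} and \ref{thm:abelian} are proved in Section~\ref{sect:prop}, and Theorem~\ref{thm:spherical} in Section~\ref{sect:spherical}.

\section{Geometry}
\label{sect:geom}

\subsection{The boundary}

Let $(\rG,X)$ be split and $\mathrm R$ the stabilizer of $x_0\in X^\circ(F)$. After moving $x_0$, we may assume that $\rT$ contains a maximal torus of $\mathrm R$. Replace $\rT$ by a complement of this subtorus. Then $\mathrm R\subset\rU$, the quotient $E:=\rU/\mathrm R$ is an affine space, and
$$
\rT\times E\to X^\circ,\qquad (t,u\mathrm R)\mapsto tux_0,
$$
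is an isomorphism. Let $M$ be the character lattice of $\rT$ and $D_\al$, $\al\in\cA$, the boundary components. Define cocharacters $v_\al$ by $\ord_{D_\al}(\chi)=\langle\chi,v_\al\rangle$ for $\chi\in M$.

\begin{prop}
\label{prop:geom}
There is an exact sequence
$$
0\to M\to\Z^{\cA}\to\Pic(X)\to0,
$$
and the $v_\al$ generate the cocharacter lattice. The cone $\Eff(X)$ is generated by the $D_\al$, and $-K_X$ is big.
\end{prop}

\begin{proof}
Compare \cite[Section 1]{TT}. We have $\Pic(X^\circ)=0$, the units on $X^\circ$ are multiples of characters, and $\Pic(X)$ is torsion free since $X$ is rational. By Borel's fixed point theorem, every nonempty complete linear system has an invariant member. Finally, a general wedge product of vector fields from $\mathrm{Lie}(\rG)$ is a nonzero anticanonical section vanishing on all $D_\al$.
\end{proof}

For $A\subseteq\cA$ put
$$
\cC(A):=\Big\{x\in\R_{\ge0}^A\ \Big|\ \sum x_\al v_\al=0\Big\},\qquad k(A):=\dim\cC(A).
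$$
Then $\cC(\cA)$ is the dual cone of $\Eff(X)$, and $\cC(A)$ is a proper face of it for $A\ne\cA$. In $\Pic(X)_\Q$ we write
$$
L=\sum l_\al D_\al,\qquad aL+K_X=\sum e_\al D_\al,\qquad l_\al>0,\quad e_\al\ge0 .
$$
With $\cA_L:=\{\al\mid e_\al=0\}$ we have $b=k(\cA_L)$, by duality of faces.

\subsection{Additive functions}

Let $\rU^*:=\mathrm{Hom}(\rU,\mathbb G_a)$, and let $\rU^*_0$ be the subspace of homomorphisms vanishing on $\mathrm R$; these are regular functions on $E$. Fix a linear projection $\mathrm{pr}:\rU^*\to\rU^*_0$. For $\ell\in\rU^*$ put $\ell^t(u):=\ell(tut^{-1})$ and
$$
\rT_\ell:=\{t\in\rT\mid \ell^t\in\rU_0^*\},\qquad p_\ell(t,y):=\mathrm{pr}(\ell^t)(y).
$$
The subvariety $\rT_\ell$ is defined by Laurent polynomials $g_{\ell,i}$, and $p_\ell$ is a regular function on $X^\circ$.

For each $\al$ choose a basis $1,\eta_{\al,1},\eta_{\al,2},\dots$ of $F\oplus\rU_0^*$ adapted to $\ord_{D_\al}$: the order of a linear combination is the least order of its terms. Put $m_{\al,i}:=\ord_{D_\al}(\eta_{\al,i})$ and write
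\begin{equation}
\label{eqn:p}
p_\ell(t,y)=f_{\ell,\al}(t)+\sum_i h_{\ell,\al,i}(t)\,\eta_{\al,i}(y).
\end{equation}
The Laurent polynomials $f_{\ell,\al}$, $g_{\ell,i}$ and $h_{\ell,\al,i}$ depend linearly on $\ell$.

\section{Kloosterman fractions}
\label{sect:kloost}

\begin{nota}
Let $\mo$ be the ring of integers of $F$, $m=[F:\Q]$, $F_\infty=F\otimes\R$, and let $\Nm$ be the absolute norm. We write $|x|$ for the largest absolute value of a component of $x\in F_\infty$, $\|x\|$ for the distance from $x$ to $\mo$, and $e(x):=\exp(2\pi i\Tr x)$. Averages are denoted by $\E$.

Cubes in $F_\infty$ are taken with respect to a fixed $\Z$-basis of $\mo$ containing $1$. A cube has {\em scale} $D$ if all components of its points have absolute value in $[D/c_0,c_0D]$, where $c_0$ is a fixed large constant. A {\em $\delta$-progression} of scale $D$ is the intersection of such a cube, of side at least $\delta D$, with a residue class of $\mo$ modulo a positive integer $k\le1/\delta$.

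In this section the numbers of variables and of polynomials, and all degrees, are bounded by an integer $\Delta\ge1$. We also fix an integer $K$. The letter $C$ denotes large constants depending only on $F,\Delta,K$, which may change from line to line. We assume that $\delta\le1/2$ and $Y\ge\delta^{-C}$.
\end{nota}

\subsection{Weyl's inequality}

We use the following standard form; it is the abelian case of \cite[Theorem 8.6 and Erratum]{GT}. Suppose that the mean of $\exp(2\pi i\sum\theta_\nu n^\nu)$, with $\theta_\nu\in\R$, over the integer points of $\prod[1,N_i]$ has modulus at least $\delta$, and that all $N_i\ge\delta^{-C}$. Then there is a positive integer $k\le\delta^{-C}$ such that, for all $\nu\ne0$, the number $k\theta_\nu$ is within $\delta^{-C}N^{-\nu}$ of $\Z$.

\begin{lemm}
\label{lemm:weyl}
Let $\cP$ be a product of $\delta$-progressions of scales $N_i\ge Y$, and let $\theta_\nu\in F_\infty/\mo$. If $|\E_{n\in\cP}\,e(\sum\theta_\nu n^\nu)|\ge\delta$, then there is a positive integer $k\le\delta^{-C}$ with $\|k\theta_\nu\|\le\delta^{-C}N^{-\nu}$ for all $\nu\ne0$.
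\end{lemm}

\begin{proof}
Substitute $n_i=a_i+k_ix_i$, with $|a_i|\ll N_i$ and $x_i$ in a box with a corner at the origin. Let $\theta'_\nu$ be the new coefficients. In the integral coordinates of the $x_i$, the polynomial $\Tr(\theta'_\nu x^\nu)$ is multihomogeneous of degree $\nu$. Its coefficients include a bounded nonzero multiple of $\Tr(\theta'_\nu\omega)$ for each basis element $\omega$. This gives the assertion for the $\theta'_\nu$. It follows for the $\theta_\nu$ by descending induction on $\nu$.
\end{proof}

\subsection{From approximate to exact relations}

\begin{prop}
\label{prop:key}
Let $\cP$ be as in Lemma~\ref{lemm:weyl}, and let $\cB$ be a set of at least $\delta D^m$ elements of $\mo$ in a cube of scale $D\ge Y$. Let $\Pi_x$, $x\in\cB$, and $P_n$, $n\in\cP$, be polynomials with coefficients in $F_\infty/\mo$ such that
\begin{equation}
\label{eqn:corr}
\big|\E_{n\in\cP}\,e(\Pi_x(n)+P_n(x))\big|\ge\delta\qquad\text{for all }x\in\cB .
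\end{equation}
Suppose that the coefficient of some monomial $n^\nu$ in $\Pi_x$ is
$$
G(x)=\sum_{j=1}^r\rho_jx^{-j},\qquad \rho_j\in\fw^{-1}/\mo,\quad r\le\Delta,
$$
where $\fw$ is an ideal of norm at most $Y^K$, prime to all $x\in\cB$. If $N^\nu\ge D^rY^{1/2}$, then there is a positive integer $k\le\delta^{-C}$ with $k\rho_j=0$ for all $j$.
\end{prop}

\begin{proof}
For a finitely supported $\la:\Z\to\Z$ put
$$
\la G(x):=\sum_{\xi\in\Z}\la(\xi)G(x+\xi).
$$
Let $\partial_h$ be the function for which $\partial_hG(x)=G(x+h)-G(x)$.

\

{\em Step 1. One relation.} Let $\Xi\subset\Z$ be a set of bounded cardinality containing $0$. Let $\cE$ be a set with $\cE+\Xi\subseteq\cB$ and $\#\cE\ge\delta^CD^m$. We claim that there are positive integers $k,h_0,\dots,h_\Delta\le\delta^{-C}$ and a set $\cE'$ with $\#\cE'\ge\delta^CD^m$ (for a larger $C$) with the following properties. If $\la=k\,\partial_{h_0}*\dots*\partial_{h_\Delta}$ and $\Xi'$ is the set of subset sums of the $h_i$, then $\cE'+\Xi'\subseteq\cE$ and
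$$
\|\la G(x+\xi)\|\le\delta^{-C}N^{-\nu}\qquad(x\in\cE',\ \xi\in\Xi).
$$

To see this, multiply the averages in \eqref{eqn:corr} at the points $x+\xi$, using independent variables $n_\xi$. For a suitable function $w$, supported on $\cE$ and bounded by $1$, we get
$$
\E_{(n_\xi)}\sum_xw(x)\,e\Big(\sum_{\xi\in\Xi}\big(\Pi_{x+\xi}(n_\xi)+P_{n_\xi}(x+\xi)\big)\Big)\ge\delta^CD^m .
$$
Apply van der Corput's inequality in $x$, with shifts by positive rational integers up to $\delta^{-C}$, keeping the average over $(n_\xi)$. After $\Delta+1$ applications the polynomials $P_{n_\xi}$ have disappeared. We obtain $h_0,\dots,h_\Delta$ such that, for at least $\delta^CD^m$ elements $x$ with $x+\Xi'\subseteq\cE$,
$$
\prod_{\xi\in\Xi}\big|\E_{n\in\cP}\,e\big((\partial_{h_0}\cdots\partial_{h_\Delta}\Pi)_{x+\xi}(n)\big)\big|\ge\delta^C .
$$
Apply Lemma~\ref{lemm:weyl} to each factor and multiply the resulting integers. By the pigeonhole principle we may take the product $k$ to be independent of $x$. This proves the claim.

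\

{\em Step 2. Convolution.} Put $J:=r(K+1)$. Apply Step 1 successively for $i=0,\dots,J$, starting from $\cB$ and $\{0\}$. At stage $i$ use the set $\cE'$ from the previous stage and $\Xi=\Xi_0+\dots+\Xi_{i-1}$, and call the output $\la_i,\Xi_i$. We end with a set $\cE$ of at least $\delta^CD^m$ elements such that $\cE+\sum_i\Xi_i\subseteq\cB$ and
$$
\|\la_iG(x+\xi)\|\le\delta^{-C}N^{-\nu}\qquad\Big(x\in\cE,\ \ \xi\in\sum_{i'\ne i}\Xi_{i'},\ \ 0\le i\le J\Big).
$$
Let $\la:=\la_0*\dots*\la_J$; it is nonzero. Multiplication by $\xi$ is a derivation for the convolution product. Thus, for $j\le J$, the function $\xi^j\la$ is a sum of convolutions in each of which some factor $\la_i$ is unchanged. Hence, for $x\in\cE$, the class $(\xi^j\la)G(x)$ has a representative $\eps_j\in\fw^{-1}$ with
$$
|\eps_j|\le\delta^{-C}N^{-\nu}\qquad(0\le j\le J).
$$

\

{\em Step 3. The recurrence.} If $j+r\le J$, then $\xi^j(x+\xi)^rG(x+\xi)$ is a polynomial in $\xi$ of degree less than $J$, and is annihilated by $\la$. Expanding $(x+\xi)^r$, we find
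$$
\sum_{i=0}^r\binom ri x^{r-i}\eps_{j+i}\in\mo .
$$
This element has size at most $\delta^{-C}D^rN^{-\nu}<1$, so it is zero. Therefore
$$
|\eps_j|\ll D^{-1}\max_{1\le i\le r}|\eps_{j+i}| .
$$
Iterating $K+1$ times gives $|\eps_0|\ll D^{-K-1}$. A nonzero element of $\fw^{-1}$ has size at least $Y^{-K}$. Thus $\eps_0=0$, that is, $\la G(x)=0$ for all $x\in\cE$.

\

{\em Step 4. Partial fractions.} For $1\le j\le r$ put
$$
R_j(x):=\prod_{\la(\xi)\ne0}(x+\xi)^r\cdot\sum_\xi\la(\xi)(x+\xi)^{-j}\ \in\ \Z[x].
$$
These polynomials have bounded degree and coefficients at most $\delta^{-C}$. They are linearly independent, since the sums on the right have poles of different orders. The polynomial $\sum\rho_jR_j$ vanishes on $\cE$. The set $\cE$ contains any bounded number of points whose differences are rational integers of size at most $\delta^{-C}$. A Vandermonde determinant of such points is a nonzero integer of size at most $\delta^{-C}$ which annihilates all coefficients of $\sum\rho_jR_j$. Now apply Cramer's rule to a nonzero $r\times r$ minor of the coefficient matrix of the $R_j$.
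\end{proof}

\subsection{Sums over boxes}

For $x\in F$ let $\{x\}_\fp\in F/\mo$ be the $\fp$-primary component of the class of $x$. Then
\begin{equation}
\label{eqn:rec}
x\equiv\sum_\fp\{x\}_\fp\pmod\mo .
\end{equation}

\begin{defn}
A {\em system} of complexity at most $Q\ge2$, in variables $d=(d_\al)_{\al\in A}$, consists of
\begin{itemize}
\item an ideal $\fq$ of norm at most $Q$;
\item classes $a_\al\in\mo/\fq$ with $\ord_\fp a_\al<\ord_\fp\fq$ for all $\fp\mid\fq$;
\item Laurent polynomials $f_\al$, $g_i$, $h_{\al,i}$ in $d$, whose coefficients are integral outside $\fq$ and have height at most $Q$.
\end{itemize}
Put $\{x\}_{d_\al}:=\sum_{\fp\mid d_\al,\,\fp\nmid\fq}\{x\}_\fp$. For nonzero $d_\al\in\mo$ define
$$
w(d):=e\Big(\sum_\al\{f_\al(d)\}_{d_\al}\Big)
$$
if the $d_\al$ are pairwise coprime outside $\fq$ and, for all indices,
$$
d_\al\equiv a_\al \bmod\fq,\qquad g_i(d)=0,\qquad \{h_{\al,i}(d)\}_{d_\al}=0 .
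$$
Otherwise put $w(d):=0$.

The system is {\em regular} if all $g_i$ are zero and there is a Laurent polynomial $f$ such that, for every $\al$, neither $f-f_\al$ nor any $h_{\al,i}$ contains a negative power of $d_\al$. We then choose $f$ so that each of its terms is a term of some $f_\al$. For other systems we put $f:=0$.
\end{defn}

\begin{prop}
\label{prop:box}
There is a $\theta=\theta(F,\Delta,K)>0$ with the following property. To each system one can attach a number $c\ll1$, equal to zero unless the system is regular, such that
$$
\sum_{d\in\mathfrak B}w(d)\,e(-f(d))=\big(c+O(Y^{-\theta})\big)\vol(\mathfrak B)
$$
whenever $Q\le Y^\theta$, the box $\mathfrak B$ is a product of cubes of scales $D_\al\in[Y,Y^K]$ and sides at least $Y^{-\theta}D_\al$, and
\begin{equation}
\label{eqn:balanced}
Y^{-\theta}\le D^\mu\le Y^\theta\quad\text{for all monomials $d^\mu$ occurring in the $f_\al$}.
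\end{equation}
\end{prop}

\begin{proof}
Put $\delta=Y^{-\theta}$. We take $\theta$ small and may assume that $Y$ is large. We detect the coprimality of $d_\al$ and $d_\beta$ by a M\"obius sum over their common divisors $\fe_{\al\beta}$ prime to $\fq$. By the divisor bound, the terms with some $\Nm\fe_{\al\beta}>Z$ contribute
\begin{equation}
\label{eqn:sieve}
\ll_\eps Y^\eps Z^{-1}\prod D_\al^m\ll\delta^{-C}Z^{-1}\vol(\mathfrak B).
\end{equation}

Suppose that the system is regular. By \eqref{eqn:rec}, the nonzero summands are equal to $e(-\sum_{\fp\mid\fq}\{f(d)\}_\fp)$. This is periodic modulo an ideal of norm at most $Q^C$. Take $Z=\delta^{-C}$ and count lattice points in residue classes. The resulting series of densities converges absolutely, with tail $O(Z^{-1/2})$, and $c$ is its sum.

For the other systems there are three cases.

\

{\em Case 1. Some $g_i\ne0$.} Its zeros form a proportion $O(\delta^{-C}/Y)$ of the box.

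\

{\em Case 2. Some $h_{\al,i}$ contains a negative power of $d_\al$.} Let $g$ be the coefficient of the lowest power; it is a nonzero Laurent polynomial in the other variables. We discard its zeros as in Case 1. If $w(d)\ne0$, the part of $d_\al$ prime to $\fq$ divides the numerator of $g(d)$. This leaves $O(Y^\eps)$ possibilities for $d_\al$ when the other variables are fixed.

\

{\em Case 3. All $g_i$ are zero and no $h_{\al,i}$ contains a negative power of $d_\al$.} Let $c_{\al,\mu}$ be the coefficient of $d^\mu$ in $f_\al$. Write $\mu=\mu^+-\mu^-$ and let $I_\mu$ be the support of $\mu^-$. Call $\mu$ {\em essential} if $c_{\al,\mu}$ is not constant for $\al\in I_\mu$. Such exponents exist, since the system is not regular. Choose an essential $\mu_0$ for which $I:=I_{\mu_0}$ is maximal, and $\al_0,\beta\in I$ with $c_{\al_0,\mu_0}\ne c_{\beta,\mu_0}$. We assume that $|\sum w(d)|\ge\delta\vol(\mathfrak B)$ and derive a contradiction.

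Subtract one and the same Laurent polynomial $f^*$ from all $f_\al$, so that afterwards
\begin{itemize}
\item $c_{\al,\mu}=0$ if $\al\in I_\mu$ and $\mu$ is not essential;
\item $c_{\al_0,\mu}=0$ if $\al_0\in I_\mu$.
\end{itemize}
By \eqref{eqn:rec}, this multiplies $w(d)$ by $e(-f^*(d))$ and by a periodic function. By \eqref{eqn:balanced}, the first factor is nearly constant on boxes of relative side $\delta^C$. We pass to such a box and to a residue class. Using \eqref{eqn:sieve}, we remove the coprimality conditions for all pairs not contained in $I$. We obtain a product $\cP=\prod\cP_\al$ of $\delta^C$-progressions with
$$
\Big|\E_{d\in\cP}\,\mathbf 1(d_I)\,e\Big(\sum_{\mu\text{ essential}}\vartheta_\mu(d)\,d^{\mu^+}\Big)\Big|\ge\delta^C,
\qquad
\vartheta_\mu(d):=\sum_{\al\in I_\mu}\{c_{\al,\mu}d^{-\mu^-}\}_{d_\al}.
$$
Here $\mathbf 1(d_I)$ is the indicator function of the remaining coprimality conditions. The term indexed by $\mu$ is a polynomial in the variables outside $I_\mu$.

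Put $I':=I\setminus\{\al_0\}$ and write $x=d_{\al_0}$, $y=d_{I'}$, $n=d_{A\setminus I}$. For each $\gamma\in I'$ apply Weyl differencing $\Delta+1$ times in $y_\gamma$, with shifts $h_{\gamma,i}\in\cP_\gamma-\cP_\gamma$. Denote the product of all difference operators by $\partial_h$. The sums of $y_\gamma$ and a subset of the $h_{\gamma,i}$ will be called the {\em vertices} of $y_\gamma$.

All terms with $I'\not\subseteq I_\mu$ disappear. If $I'\subseteq I_\mu$, then either $\al_0\notin I_\mu$ and the term is a polynomial in $x$, or $I_\mu=I$, by maximality, and it is a polynomial in $n$. So for a proportion $\delta^C$ of the pairs $(y,h)$ we obtain \eqref{eqn:corr}, with $\delta^C$ in place of $\delta$, with
$$
\Pi_x(n)=\sum_{I_\mu=I}\partial_h\vartheta_\mu(x,y)\,n^{\mu^+},
$$
and with a set $\cB$ of elements $x$ prime to all vertices outside $\fq$.

Let $\nu=\mu_0^+$. The coefficient of $n^\nu$ is $\sum_{j=1}^r\rho_jx^{-j}$, where
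$$
\rho_j=\partial_h\sum_{\gamma\in I'}\{f_{\gamma,j}(y)\}_{y_\gamma},\qquad
f_{\gamma,j}(y):=\sum_\mu c_{\gamma,\mu}\prod_{\gamma'\in I'}y_{\gamma'}^{\mu_{\gamma'}} .
$$
The last sum is over essential $\mu$ with $I_\mu=I$, $\mu^+=\nu$ and $\mu_{\al_0}=-j$, and $r$ is the largest $j$ that occurs. For an exponent $\mu$ with $j=r$, condition \eqref{eqn:balanced} and $\#I\ge2$ give
$$
D^\nu\ge\delta D^{\mu^-}\ge D_{\al_0}^rY^{1/2}.
$$
Thus Proposition~\ref{prop:key} applies, with a larger $K$. For a proportion $\delta^C$ of the pairs $(y,h)$, all $\rho_j$ are therefore annihilated by a positive integer $k\le\delta^{-C}$.

It remains to see that this is rare. Let $j$ correspond to $\mu_0$, so that $f_{\beta,j}\ne0$. Let $y_\beta^{-i}R(y')$ be its lowest term in $y_\beta$. Here $i\ge1$, and primes denote the variables and shifts with indices in $I'\setminus\{\beta\}$. All exponents in $R$ are negative; if there are no such indices, $R$ is a nonzero constant. Hence $\partial_{h'}R(y')$ is a nonzero rational function: it tends to $\pm R(y')$ as $h'\to\infty$. After discarding a proportion $O(\delta^{-C}/Y)$ of the pairs, we may assume that $\partial_{h'}R(y')$ and all nonempty subset sums of the shifts of $y_\beta$ are nonzero.

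Fix $y'$ and $h$. Let $\mathfrak n$ be the product of $\fq$, these subset sums, the numerator of $\partial_{h'}R(y')$, and the vertices of $y'$. Its norm is at most $Y^C$. If $\fp\mid y_\beta$ and $\fp\nmid\mathfrak n$, then $\fp$ divides no other vertex, and the $\fp$-component of $\rho_j$ has valuation exactly $-i\ord_\fp y_\beta$. So the part of $y_\beta$ prime to $\mathfrak n$ divides $k$. There are $O(Y^\eps)$ ideals of norm at most $Y^C$ composed of primes dividing $\mathfrak n$. This leaves $O(\delta^{-C}Y^\eps)$ values of $y_\beta$, out of at least $\delta^CY^m$. For small $\theta$ we have reached a contradiction.
\end{proof}

\section{Dirichlet series}
\label{sect:series}

\subsection{Summation}

\begin{defn}
A function $\Phi$, holomorphic for $\Re(z)>0$, has {\em order} $k$ and {\em size} $S$ if $z^k\Phi(z)$ extends holomorphically to a strip $-\delta\le\Re(z)\le1$, and satisfies
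$$
|z^k\Phi(z)|\ll S\,(1+|z|)^C
$$
there. For a family of functions, $\delta>0$, $C$ and the implied constant are required to be uniform. Thus the order is an upper bound for the order of the pole at $0$.
\end{defn}

\begin{lemm}
\label{lemm:sum}
Let $\Phi_j$, $j\ge0$, have order $k$ and size $2^{C_0j}S$ in the strip $-\delta_0\le\Re(z)\le1$. Put $K_0:=2C_0/\delta_0$. Suppose that there is a $\theta>0$ such that, for every $\eta>0$,
$$
|\Phi_j(z)|\ll_\eta 2^{-j\min(\theta,K_0\eta)}S\,(1+|z|)^C\qquad(\eta\le\Re(z)\le1).
$$
Then $\sum\Phi_j$ has order $k$ and size $S$, and $\sum z^k\Phi_j(z)$ converges uniformly near $z=0$.
\end{lemm}

\begin{proof}
Decreasing $\theta$, we may assume that $\eta:=\theta/K_0\le1$. Apply the three lines theorem to $z^k\Phi_j(z)$, divided by a power of $z+\delta_0+1$, between $\Re(z)=-\delta_0$ and $\Re(z)=\eta$. The exponent of $2^j$ in the resulting bound is an affine function of $\Re(z)$. Its value at $0$ is
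$$
\frac{C_0\eta-\theta\delta_0}{\eta+\delta_0}<0 .
$$
So it is negative on an interval $[-\delta,\eta]$ with $\delta>0$, and we may sum over $j$.
\end{proof}

\subsection{Continuation}

Fix a fundamental domain $\Omega=\R_{>0}\cdot\Omega^1$ for $\mo^\times$ in $F_\infty^\times$, where $\Omega^1$ is a relatively compact subset of $\{\Nm=1\}$ with piecewise smooth boundary. For $A\subseteq\cA$ and $d=(d_\al)_{\al\in A}$ put $d^v:=\prod v_\al(d_\al)\in\rT$. From now on, we consider only systems for which the monomials of the $f_\al$ are of the form $\chi(d^v)$, with $\chi$ in a fixed finite subset of $M$.

A {\em weight} of complexity at most $Q$ is a function $W_z$ on $\rT(F_\infty)$, entire in $z$, such that
\begin{itemize}
\item on its support, $|\chi(t)^{\pm1}|\le Q$ for all $\chi$ in a fixed basis of $M$;
\item for $|\Re(z)|\le1$, its supremum and its Lipschitz constant, with respect to an invariant metric, are at most $Q(1+|z|)$.
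\end{itemize}
Given a system and a weight, both of complexity at most $Q$, define
\begin{equation}
\label{eqn:Phi}
\Phi(z):=\sum_{d\in(\mo\cap\Omega)^A}w(d)\,W_z(d^v)\prod_\al\Nm(d_\al)^{-1-l_\al z}.
\end{equation}
Let $\Omega_Y:=\{x\in\Omega\mid\Nm(x)>Y^m\}$, let $\Phi_Y$ be the part of \eqref{eqn:Phi} with $d\in\Omega_Y^A$, and put
$$
J_Y(z):=\int_{\Omega_Y^A}e(f(x))\,W_z(x^v)\prod_\al\Nm(x_\al)^{-1-l_\al z}\,dx .
$$

\begin{lemm}
\label{lemm:cone}
For $Y\ge1$ the function $J_Y$ has order $k(A)$ and size $(QY)^C$.
\end{lemm}

\begin{proof}
Write $x_\al=Y\exp(y_\al/m)\,\omega_\al$ with $y_\al>0$ and $\omega_\al\in\Omega^1$. The factor $e(f)W_z$ depends on $y$ only through $u=\sum y_\al v_\al$, and it vanishes unless $|u|\ll\log(QY)$. By Fubini's theorem it suffices to treat the integral of $\exp(-z\sum l_\al y_\al)$ over the polyhedron
$$
\Big\{y\in\R_{\ge0}^A\ \Big|\ \sum y_\al v_\al=u\Big\}.
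$$
This integral equals $z\int_0^\infty V(R)\exp(-zR)\,dR$, where $V(R)$ is the volume of the part with $\sum l_\al y_\al\le R$. Beyond the last vertex, that is, for $R\ge R_0\asymp\log(QY)$, the function $V$ is a polynomial with coefficients $O(R_0^C)$. Its degree is at most $k(A)$, since the recession cone of the polyhedron is $\cC(A)$. Now integrate separately over $[0,R_0]$ and $[R_0,\infty)$.
\end{proof}

\begin{thm}
\label{thm:series}
The series $\Phi$ has order $k(A)$ and size $Q^C$. If $A\neq\emptyset$ and the system is not regular, the same holds with order $\max_{A'\subsetneq A}k(A')$.
\end{thm}

\begin{proof}
We use induction on $\#A$; the case $A=\emptyset$ is clear.

Fix a value of one variable $d_\beta$, with $\Nm(d_\beta)\le Y^m$, and let $\fd$ be its part prime to $\fq$. Coprimality with $d_\beta$, and the classes $\{f_\beta(d)\}_{d_\beta}$ and $\{h_{\beta,i}(d)\}_{d_\beta}$, depend only on the other variables modulo $\fd^\Delta$. So the corresponding part of $\Phi$ is a combination of at most $(QY)^C$ series in fewer variables, with modulus $\fq\fd^\Delta$ and complexity at most $(QY)^C$. The same holds when several variables are fixed. By inclusion and exclusion, $\Phi-\Phi_Y$ has order $\max_{A'\subsetneq A}k(A')$ and size $(QY)^C$.

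Put $E_Y:=\Phi_Y-cJ_Y$, with $c$ from Proposition~\ref{prop:box}; this number does not depend on $K$. By Lemma~\ref{lemm:cone}, the function $\Phi-E_Y$ has the asserted order and size $(QY)^{C_0}$, in some strip $-\delta_0\le\Re(z)\le1$. Let $K_0=2C_0/\delta_0$. Only now do we choose $K$, so large that $Kml_\al\ge2K_0$ for all $\al$. Let $\theta$ be given by Proposition~\ref{prop:box}, and let $Y\ge Y_0:=Q^C$, with $C$ large.

We estimate $E_Y(z)$ for $\eta\le\Re(z)\le1$. The range in which some $\Nm(d_\al)$ exceeds $Y^{Km}$ contributes
$$
\ll_\eta Q(1+|z|)Y^{-K_0\eta}
$$
to the sum and to the integral. Cut the rest into $O((\log Y)^{\#A})$ dyadic cells, and each cell into boxes of relative side $Y^{-\theta}$. The boxes which meet the boundary of a cell form a proportion $O(Y^{-\theta})$ of it. Those which meet the support of $W_z(d^v)$ satisfy \eqref{eqn:balanced}. On each of them the function
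$$
e(f(d))\,W_z(d^v)\prod\Nm(d_\al)^{-1-l_\al z}
$$
varies by $O(Q^C(1+|z|)Y^{-\theta}\prod D_\al^{-m})$. Proposition~\ref{prop:box} now gives
$$
E_Y(z)\ll_\eta Q^C(1+|z|)\,Y^{-\min(\theta/2,\,K_0\eta)} .
$$
With $Y_j=2^jY_0$ we have
$$
\Phi=(\Phi-E_{Y_0})+\sum_{j\ge0}(E_{Y_j}-E_{Y_{j+1}}),
$$
and Lemma~\ref{lemm:sum} applies to the last sum.
\end{proof}

\section{Height integrals}
\label{sect:local}

\subsection{Unfolding}
\label{sect:unfold}

Write $s=a+z$. For $\phi\in\mathsf C^\infty(X(F_\infty))$ put
$$
\zZ(s;\phi;u):=\sum_{x\in X^\circ(F)}\phi(u_\infty x)H(u;x)^{-s},
$$
and let $\zZ_\ell(s;\phi)$ be its integral against $\psi(\ell(u))$ over $\rU(\A)/\rU(F)$. We use Tamagawa measures on unipotent groups and on $E$, and normalize $\psi$ by $\psi_\fp(x)=e(\{x\}_\fp)$.

The ratio $\|u_v\sigma\|_v/\|\sigma\|_v$ is a smooth function on $\rU(F_v)\times X(F_v)$. For almost all $v$ it is equal to $1$ when $u_v$ is integral. As in \cite{CLT} and \cite{ST}, this has three consequences:
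\begin{enumerate}
\item $\zZ_\ell(s;\phi)=0$ unless $\ell$ lies in a fixed lattice, as we assume from now on;
\item $\zZ(s)\asymp\zZ_0(s)$ for bounded real $s$, since $\rU(\A)/\rU(F)$ is compact;
\item the derivative of $\zZ(s;\phi;u)$ under left translation by $\partial\in\mathrm{Lie}\,\rU(F_\infty)$ is $\zZ(s;\partial\phi+s\varphi_\partial\phi;u)$, with $\varphi_\partial\in\mathsf C^\infty(X(F_\infty))$.
\end{enumerate}

Let $\omega$ be the product of invariant volume forms on $\rT$ and $E$, and write $\mathrm{div}(\omega)=-\sum\kappa_\al D_\al$. Choose smooth adelic metrics on the $\mathcal O(D_\al)$ and let $H_{\al,v}$ be the inverse norm of the canonical section. Then
$$
\tau_v:=\prod_\al H_{\al,v}^{-\kappa_\al}\,|\omega|_v
$$
is a smooth positive measure on $X(F_v)$. The canonical sections are $\rU$-invariant, so that $H(u;x)^{-s}=\prod_v\mathsf h_{z,v}(u_vx)$, where
$$
\mathsf h_{z,v}=\varphi_v\,(\varphi_v')^z\prod_\al H_{\al,v}^{-\kappa_\al-e_\al-l_\al z}.
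$$
Here $\varphi_v,\varphi'_v$ are smooth positive functions on $X(F_v)$, equal to $1$ for almost all $v$.

The $\rU(F)$-orbits on $X^\circ(F)$ are indexed by $t\in\rT(F)$, and the stabilizer of $tx_0$ is $t\mathrm Rt^{-1}$. An orbit contributes only if $\ell$ vanishes on this group. Unfolding and conjugating by $t$, we get
\begin{equation}
\label{eqn:unfold}
\zZ_\ell(s;\phi)=\sum_{t\in\rT_\ell(F)}\int_{E(\A)}\phi(t,y_\infty)\prod_v\mathsf h_{z,v}(t,y_v)\,\psi(p_\ell(t,y))\,dy .
\end{equation}
The estimates below, applied to $\ell=0$, $\phi=1$ and real $z$, justify this for $\Re(z)>0$.

\begin{nota}
Let $S$ be a large finite set of places. It contains the archimedean places, the ramified places, those of small residue characteristic, and generators of the class group. Outside $S$ all geometric data have good reduction, the metrics come from integral models, and $\ell$ is integral. For $\fp\notin S$ let $q=\Nm\fp$. Write $I_\fp(t)$ for the local factor of the integral in \eqref{eqn:unfold}, and $I_S(t)$ for the factor at $S$. The valuation $\ord t$ of $t\in\rT(F_\fp)$ is a cocharacter. Below, $c$ denotes small positive constants.
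\end{nota}

\subsection{Good places}

Let $X_\al\subset X^\circ(F_\fp)$ be the set of points which meet $D_\al$ with multiplicity one and meet no other component. Such contacts also govern the analysis in \cite{TTT}. For $j\ge1$ put $M_{\al,j}(t):=\psi_\fp(f_{\ell,\al}(t))$ if
$$
\ord t=jv_\al\qquad\text{and}\qquad \ord_\fp h_{\ell,\al,i}(t)+jm_{\al,i}\ge0\quad\text{for all }i,
$$
and $M_{\al,j}(t):=0$ otherwise.

\begin{lemm}
\label{lemm:contact}
The contribution of $X_\al$ to $I_\fp(t)$ vanishes unless $\ord t=v_\al$. In that case it is
$$
q^{-1-e_\al-l_\al z}\big(M_{\al,1}(t)+O(q^{-1/2})\big),
$$
uniformly in $t$ and $\ell$.
\end{lemm}

\begin{proof}
The set $X_\al$ is stable under $\rT(\mo_\fp)$. So it is the product of $\{\ord t=v_\al\}$ and a subset of $E(F_\fp)$. By \eqref{eqn:p}, it suffices to show that, for {\em constants} $c_i\in F_\fp$,
$$
q\int_{X_\al}\psi_\fp\Big(\sum c_i\eta_{\al,i}\Big)d\tau_\fp
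$$
is $1+O(q^{-1/2})$ if $\ord_\fp c_i+m_{\al,i}\ge0$ for all $i$, and $O(q^{-1/2})$ otherwise.

Fix an affine open $V\subset X$ meeting $D_\al$, on which the boundary is smooth and given by an equation $u=0$ of $D_\al$. Write $\eta_{\al,i}=u^{m_{\al,i}}\eta_i'$ with $\eta'_i$ regular on $V$. The points of $X_\al$ which do not reduce into $V$ have measure $O(q^{-2})$. The others are the integral points of the smooth scheme
$$
\mathcal V:=\{(x,\xi)\in V\times\mathbb G_m\mid u(x)=\varpi\xi\},
$$
where $\varpi$ is a uniformizer, and $q\tau_\fp$ is its canonical measure. The special fiber $(D_\al\cap V)\times\mathbb G_m$ is geometrically integral. The first assertion now follows from the Lang--Weil estimate.

In the second case the phase is $\varpi^{-k}R$, where $k\ge1$ and $R=\sum c_i'\xi^{m_{\al,i}}\eta'_i$, with $c'_i\in\mo_\fp$ not all in $\fp$. Since our basis is adapted, the functions $1$ and $\xi^{m_{\al,i}}\eta'_i$ are linearly independent on $(D_\al\cap V)\times\mathbb G_m$. They remain so modulo $\fp\notin S$. Thus the reduction $\bar R$ is nonconstant, of degree small compared with the characteristic. If $k=1$, Weil's bound, applied to a family of curve sections, gives $O(q^{-1/2})$. If $k\ge2$, the integral vanishes on each residue disc on which $d\bar R\ne0$. The remaining discs have total measure $O(q^{-1})$.
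\end{proof}

\begin{lemm}
\label{lemm:good}
Put
$$
M_\fp:=\mathbf 1_{\rT(\mo_\fp)}+\sum_{\al\in\cA_L}\sum_{j\ge1}q^{-j(1+l_\al z)}M_{\al,j}.
$$
Then $I_\fp=M_\fp+\sum_{j\ge1}R_{\fp,j}$, where $R_{\fp,j}$ is entire in $z$, is supported on $|\ord t|\le Cj$, and is invariant under the congruence subgroup of level $\fp^{Cj}$. It is $O(q^{Cj})$ for $\Re(z)\ge-1$, and there is a $\delta>0$ such that
$$
R_{\fp,j}\ll q^{-1-cj}\qquad(\Re(z)\ge-\delta).
$$
\end{lemm}

\begin{proof}
Let $X^{(j)}$ be the set of points which meet $\sum D_\al$ with multiplicity $j$. The contribution of $X^{(0)}$ is $\mathbf 1_{\rT(\mo_\fp)}$. Define $R_{\fp,j}$ as the contribution of $X^{(j)}$ minus the terms of $M_\fp$ with index $j$. A fixed regular function on $X^\circ$ has absolute value at most $q^{Cj}$ on $X^{(j)}$. This gives the support and the invariance.

The bounds for $j=1$ follow from Lemma~\ref{lemm:contact}. Let $j\ge2$. Then $\tau_\fp(X^{(j)})\ll q^{-2}$, since the boundary is smooth outside codimension two in $X$. We also have $\tau_\fp(X^{(j)})\ll q^{-cj}$, by Weierstrass preparation applied to a local equation of the boundary. Hence $\tau_\fp(X^{(j)})\ll q^{-3/2-cj}$. The bounds follow, because $X^{(j)}$ is $\rT(\mo_\fp)$-stable and $\prod H_{\al,\fp}=q^j$ on it.
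\end{proof}

\subsection{Bad places}

\begin{lemm}
\label{lemm:bad}
Let $\|\phi\|_{\mathsf C^1}\le1$. Then $I_S=\sum_{j\ge0}R_{S,j}$, where $R_{S,j}$ is entire in $z$ and
\begin{itemize}
\item on its support, $|\chi(t)|_v^{\pm1}\ll2^{Cj}$ for $v\in S$ and $\chi$ in a basis of $M$;
\item at the finite places it is invariant under a congruence subgroup whose level has norm $O(2^{Cj})$;
\item for $|\Re(z)|\le1$, it is bounded by $O(2^{Cj}(1+|\ell|)(1+|z|))$, together with its first invariant derivatives on $\rT(F_\infty)$;
\item $R_{S,j}\ll2^{-cj}$ for $-\delta\le\Re(z)\le1$.
\end{itemize}
\end{lemm}

\begin{proof}
Use a smooth dyadic partition of unity in $H_S:=\prod_{v\in S}\prod_\al H_{\al,v}$. Where $H_S\asymp2^j$, a fixed regular function on $X^\circ$ is $O(2^{Cj})$ at every $v\in S$. The logarithmic derivatives of the $H_{\al,v}$ along $\rT(F_\infty)$ are bounded, and at finite places the $H_{\al,v}$ are invariant under an open subgroup. This gives the first three properties.

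The absolute value of $\mathsf h_{z,v}$ changes by a bounded factor when $t$ moves in a fixed neighborhood. So $R_{S,j}$ is bounded by a multiple of $\int H_S^{C\delta}\prod_{v\in S}d\tau_v$, taken over $H_S\asymp2^j$. A small positive power of $H_S$ is integrable, which gives the last property.
\end{proof}

\section{Analytic properties of the height zeta function}
\label{sect:prop}

\subsection{Fourier coefficients}

The following proposition contains Theorem~\ref{thm:abelian}.

\begin{prop}
\label{prop:coeff}
The function $\zZ_\ell(a+z;\phi)$ has order $b$ and size $(1+|\ell|)^C\|\phi\|_{\mathsf C^1}$. If $L=-K_X$ and $\ell\ne0$, it has order $b-1$.
\end{prop}

\begin{proof}
Assume that $\|\phi\|_{\mathsf C^1}=1$. For $j\ge0$ and an ideal $\fm=\prod\fp^{j_\fp}$ prime to $S$, put
$$
\Sigma:=S\cup\{\fp\mid\fm\},\qquad R_{\fm,j}:=R_{S,j}\prod_{\fp\mid\fm}R_{\fp,j_\fp},\qquad Q:=2^j\,\Nm\fm\,(2+|\ell|).
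$$
Then $\zZ_\ell$ is the sum over $\fm$ and $j$ of
$$
Z_{\fm,j}(z):=\sum_{t\in\rT_\ell(F)}R_{\fm,j}(t)\prod_{\fp\notin\Sigma}M_\fp(t).
$$
The last product expands into a sum over tuples $(\fd_\al)_{\al\in\cA_L}$ of pairwise coprime ideals prime to $\Sigma$, subject to $\ord_\fp t=\sum_\al\ord_\fp(\fd_\al)v_\al$ for $\fp\notin\Sigma$.

Fix integral representatives of the ideal classes, supported in $S$. For one of them, $\mathfrak a_\al$, we have $\mathfrak a_\al\fd_\al=(d_\al)$, with a unique $d_\al\in\Omega$. Then $t=t_0d^v$, where $t_0$ is a unit outside $\Sigma$. The archimedean components of each $d_\al$ are of comparable size. So the support conditions and the product formula show that $t_0$ has height at most $Q^C$.

Fix $t_0$ and the $\mathfrak a_\al$. Choose an ideal $\fq$ of norm at most $Q^C$, divisible exactly by the finite places of $\Sigma$, such that $d\bmod\fq$ determines the valuations of $d$ at these places and the dependence of $R_{\fm,j}(t_0d^v)$ on them. On each residue class we obtain a series \eqref{eqn:Phi}, with $A=\cA_L$, complexity at most $Q^C$, and
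$$
f_\al(d)=f_{\ell,\al}(t_0d^v),\quad g_i(d)=g_{\ell,i}(t_0d^v),\quad h_{\al,i}(d)=d_\al^{m_{\al,i}}h_{\ell,\al,i}(t_0d^v).
$$
By Theorem~\ref{thm:series}, the function $Z_{\fm,j}$ has order $k(\cA_L)=b$ and size $Q^C$.

On the other hand, for fixed $(\fd_\al)$ there are $\ll(1+j)^C\prod_{\fp\mid\fm}(Cj_\fp)^{\dim\rT}$ possible $t$. For $\eta\le\Re(z)\le1$ this gives
$$
Z_{\fm,j}(z)\ll_\eta2^{-cj}\prod_{\fp\mid\fm}Cq^{-1-cj_\fp}.
$$
By Rankin's trick, the sum of these bounds over $2^i\le2^j\Nm\fm<2^{i+1}$ is $O_\eta(2^{-ci})$, for a smaller $c$ independent of $\eta$. Lemma~\ref{lemm:sum}, applied to these blocks, proves the first assertion.

Let $L=-K_X$, so that $\cA_L=\cA$. If none of our systems is regular, we obtain order $b-1$. Suppose that one of them is regular. The map $d\mapsto d^v$ is a surjection of tori, so $\rT_\ell=\rT$. Write $f(d)=f_0(t_0d^v)$, with $f_0$ a Laurent polynomial on $\rT$. The exponent of $d_\al$ in $\chi(d^v)$ is $\ord_{D_\al}(\chi)$. By \eqref{eqn:p} and regularity, $p_\ell-f_0$ has no pole along any $D_\al$. It is therefore constant, and $\ell=0$.
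\end{proof}

\subsection{The trivial character}

\begin{prop}
\label{prop:lower}
One has $\zZ(a+z)\asymp z^{-b}$ as $z\to0^+$.
\end{prop}

\begin{proof}
By Section~\ref{sect:unfold} and Proposition~\ref{prop:coeff}, we only need a lower bound for $\zZ_0$. Take $d_\al\in\mo\cap\Omega$, $\al\in\cA_L$, prime to $S$, with squarefree product, and with $(\log\Nm d_\al)$ within a large bounded distance of $\cC(\cA_L)$. Then $t=d^v$ lies in a fixed compact subset of $\prod_{v\in S}\rT(F_v)$.

In \eqref{eqn:unfold}, keep only those $y$ which lie in a fixed compact neighborhood at $S$, satisfy $(t,y_\fp)\in X_\al$ for $\fp\mid d_\al$, and are integral elsewhere. Different $d$ give disjoint sets of pairs $(t,y)$. By Lemma~\ref{lemm:contact}, each $d$ contributes
$$
\gg\prod_\al\Nm(d_\al)^{-1-l_\al z}\prod_{\fp\mid d_\al}(1-Cq^{-1/2}).
$$
If $S$ is large, then in every dyadic cell with large sides a positive proportion of the $d$ have squarefree product prime to $S$ and satisfy $\prod(1-Cq^{-1/2})\ge1/2$. Summing over the cells along $\cC(\cA_L)$ gives the claim.
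\end{proof}

For $L=-K_X$ let $\tau(-\mathcal K_X)$ be Peyre's Tamagawa number, and put
$$
\al^*(X):=\int_{\cC(\cA)}\exp\langle K_X,x\rangle\,dx,
$$
with $dx$ normalized by the lattice dual to $\Pic(X)$. Since $X$ is rational and split, Peyre's constant is $\al^*(X)\tau(-\mathcal K_X)/(b-1)!$. The next statement is a variant of \cite[Theorem 2.1]{TT}.

\begin{prop}
\label{prop:peyre}
For $L=-K_X$ one has
$$
\lim_{z\to0}z^b\zZ_0(1+z)=\al^*(X)\,\tau(-\mathcal K_X).
$$
\end{prop}

\begin{proof}
Give the ideles the Haar measure obtained from the self-dual additive measures, with convergence factors $(1-q^{-1})^{-1}$. The classes of norm one then have volume $\varrho:=\mathrm{res}_{s=1}\zeta_F(s)$. Let $dt$ be the corresponding measure on $\rT(\A)$. For $\ell=0$,
$$
Z_{\fm,j}(z)=\sum_{(\fd_\al)}\widetilde R(\fd^v)\prod_\al\Nm\fd_\al^{-1-l_\al z},\qquad
\widetilde R(t'):=\sum_{t\in\rT(F)}(R_{\fm,j}\otimes\mathbf 1)(t/t').
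$$
Here ideals are regarded as ideles, and $\mathbf 1$ is the indicator function of $\prod_{\fp\notin\Sigma}\rT(\mo_\fp)$. The function $\widetilde R$ is continuous and compactly supported on $\rT(\A)/\rT(F)$.

Weight the pairwise coprime tuples $(\fd_\al)$ by $\prod\Nm\fd_\al^{-1}$. By Hecke's theorem and M\"obius inversion, as all norms tend to infinity they become equidistributed in $(\A^\times/F^\times)^{\cA}$, modulo units outside $\Sigma$, with density
$$
c_\Sigma=\prod_{\fp\in\Sigma}(1-q^{-1})^{\#\cA}\prod_{\fp\notin\Sigma}(1-q^{-1})^{\#\cA}\Big(1+\frac{\#\cA}{q-1}\Big).
$$
The last factor is $\int M_\fp\,dt$ at $z=0$. The ranges in which one norm stays bounded contribute $O(z^{1-b})$. By Proposition~\ref{prop:geom}, the map $\mathbb G_m^{\cA}\to\rT$ is a split surjection with kernel $\mathbb G_m^b$. Hence
$$
\lim_{z\to0^+}z^bZ_{\fm,j}(z)=\al^*(X)\,\varrho^b\,c_\Sigma\int R_{\fm,j}|_{z=0}\,dt .
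$$
By the uniform convergence in Lemma~\ref{lemm:sum}, we may sum over $\fm$ and $j$. The result is
$$
\al^*(X)\,\varrho^b\int I_\infty\,dt\ \prod_\fp(1-q^{-1})^{\#\cA}\int I_\fp\,dt ,
$$
where $I_v$ now denotes the local factor in \eqref{eqn:unfold} at any place, for $z=0$. The measure $\mathsf h_{0,v}|\omega|_v$ is the local Tamagawa measure, and $\#\cA-\dim\rT=b$. So this expression equals $\al^*(X)\tau(-\mathcal K_X)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Since $\rU$ is a vector group, Fourier inversion gives $\zZ(s)=\sum_\ell\zZ_\ell(s)$ for $\Re(s)>a$. Integrate by parts with a power of a Laplacian on $\rU(F_\infty)$. For a suitable Euclidean norm $|\cdot|$ we obtain
$$
(1+|\ell|^2)^k\,\zZ_\ell(s)=\zZ_\ell(s;\phi_{k,s}),
$$
where $\phi_{k,s}$ is a polynomial in $s$ with coefficients in $\mathsf C^\infty(X(F_\infty))$, independent of $\ell$. Take $k$ large. By Proposition~\ref{prop:coeff}, the series $\sum_\ell z^b\zZ_\ell(a+z)$ converges in a strip $-\delta\le\Re(z)\le1$, with polynomial growth. Its value at $z=0$ is positive by Proposition~\ref{prop:lower}. This proves (Z). For $L=-K_X$ only $\ell=0$ contributes to this value, and Proposition~\ref{prop:peyre} gives Peyre's constant. \qed

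\section{Spherical varieties}
\label{sect:spherical}

We prove Theorem~\ref{thm:spherical}. Now $\rG$ is the reductive group, $\rB=\rT\ltimes\rU$ is a Borel subgroup, $O$ is the open $\rG$-orbit, and $X^\circ\subseteq O$ is the open $\rB$-orbit. There are finitely many $\rB$-orbits in $O$; see \cite{Kn} for this, and for the method of the next lemma.

\subsection{Orbits}

\begin{lemm}
Every point of $O$ has a connected stabilizer in $\rB$.
\end{lemm}

\begin{proof}
We work over $\bar F$ and use descending induction on $\dim\rB y$. If $\rB y$ is not open, there is a minimal parabolic $\mathrm P\supset\rB$ with $\dim\mathrm Py>\dim\rB y$. The $\rB$-orbits in $\mathrm Py$ correspond to the $\mathrm P_y$-orbits in $\rB\backslash\mathrm P=\mathbb P^1$, with isomorphic stabilizers. The open $\mathrm P_y$-orbit is connected, and by induction so is its stabilizer. Hence $\mathrm P_y$ is connected. Its other orbits are therefore fixed points, and $\rB_y=\mathrm P_y$.
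\end{proof}

Choose a projective equivariant resolution of each orbit closure, which is an isomorphism over the orbit. Enlarge $F$ so that $\rG$ is split, all $\rB$-orbits have rational points, and all resolutions of positive dimension are split. The augmented base locus of $L$ is $\rG$-stable, so it misses $O$. Thus $L$ is big on the resolution attached to each orbit $V$; let $a_V,b_V$ be its invariants there. An orbit consisting of one point contributes an entire function and can be ignored.

Finitely many $\rG(F)$-translates of $X^\circ$ cover $O$, and each translation changes heights by a bounded factor. By Proposition~\ref{prop:lower}, the height zeta function of $O$ converges for $\Re(z)>0$ and is $\asymp z^{-b}$ as $z\to0^+$. The same proposition, applied to $V$, then gives $(a_V,b_V)\le(a,b)$ in the lexicographic order.

\subsection{Fourier expansion}

The simply connected cover of $[\rG,\rG]$ is a product of special linear groups, and $L$ is linearized for it. We write the argument for one factor $\SL_n$; in general it is applied to the factors in turn. Define $H(g;x)$ by \eqref{eqn:twist}, and consider
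$$
\zZ(s;\phi;g):=\sum_{x\in O(F)}\phi(g_\infty x)H(g;x)^{-s},\qquad g\in\SL_n(\A)/\SL_n(F).
$$
For $2\le k\le n+1$ let $\rU_k$ be the group of upper unitriangular matrices whose first $k-1$ columns are those of the identity. For $c=(c_k,\dots,c_n)$ put
$$
W_{k,c}(s;\phi;g):=\int_{\rU_k(\A)/\rU_k(F)}\zZ(s;\phi;gu)\,\psi\Big(\sum_{i\ge k}c_iu_{i-1,i}\Big)\,du .
$$

\begin{prop}
\label{prop:shalika}
Let the finite part of $g$ range over a compact set. Then $W_{k,c}(a+z;\phi;g)$ vanishes unless $c$ lies in a fixed lattice. It has order $b$ and size $(\|g_\infty\|+|c|)^C\|\phi\|_{\mathsf C^C}$.
\end{prop}

\begin{proof}
The vanishing follows from left invariance under a compact open subgroup. Let $k=2$. Left translation by $g$ changes the metrics at the finite places in one of finitely many ways. It replaces $\phi$ by a function, holomorphic in $s$, of $\mathsf C^1$-norm $\ll\|g_\infty\|^C(1+|s|)\|\phi\|_{\mathsf C^1}$. Now apply Proposition~\ref{prop:coeff} to the orbits with $a_V=a$, and the trivial bound to the others.

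To pass from $k$ to $k+1$, expand $W_{k+1,c}$ in a Fourier series along the $k$-th column. The frequencies are row vectors $\xi$ in a lattice in $F^{k-1}$. The function $W_{k+1,c}$ is right invariant under $\SL_{k-1}(F)$. Write $\xi$ as $c_k$ times the last row of $\gamma^{-1}$, with $\gamma\in\SL_{k-1}(F)$, taking $\gamma=1$ for $\xi=0$. Then the term indexed by $\xi$ is
$$
W_{k,(c_k,c)}(s;\phi;g\gamma).
$$
Since the class number is finite, we can choose $\gamma$ with finite part in a fixed compact set and with $\|\gamma\|+|c_k|\ll(1+|\xi|)^C$. By induction, this term has size polynomial in $|\xi|$. Integration by parts along the column gains any power of $|\xi|$, at the cost of derivatives of $\phi$ and of powers of $\|g_\infty\|$ and $1+|s|$. So the sum over $\xi$ converges as required.
\end{proof}

Taking $k=n+1$, $\phi=1$ and $g=1$, we obtain (Z) for $O$.

Finally, let $L=-K_X$ be nef. We use a theorem of Lehmann and Tanimoto \cite[Theorem 1.1]{LT}. Suppose that $X$ is geometrically uniruled, its Picard rank equals its geometric Picard rank, $L$ is big and nef, and $aL+K_X$ is rigid. Then the rational points on all proper geometrically integral subvarieties with invariants at least $(a,b)$ lie in a thin set.

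The $\rG(F)$-translates of $V(F)$ cover $X^\circ(F)$, because $\rB(F)$ is transitive on $X^\circ(F)$. This set is not thin, so $(a_V,b_V)<(a,b)$ for $V\ne X^\circ$. By Proposition~\ref{prop:coeff}, $W_{2,c}$ then has order $b-1$ for $c\ne0$. In the expansions above, only the term in which all frequencies vanish contributes to the leading pole. Its contribution is given by Proposition~\ref{prop:peyre}. \qed

\begin{thebibliography}{99}

\bibitem{BM} V. Batyrev and Yu. Manin, {\em Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. {\bf 286} (1990), 27--43.

\bibitem{BT} V. Batyrev and Yu. Tschinkel, {\em Manin's conjecture for toric varieties}, J. Algebraic Geom. {\bf 7} (1998), 15--53.

\bibitem{BBDG} V. Blomer, J. Br\"udern, U. Derenthal and G. Gagliardi, {\em The Manin--Peyre conjecture for smooth spherical Fano varieties of semisimple rank one}, arXiv:2004.09357.

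\bibitem{CLT01} A. Chambert-Loir and Yu. Tschinkel, {\em Fonctions z\^eta des hauteurs des espaces fibr\'es}, in: Rational points on algebraic varieties, Progr. Math. {\bf 199} (2001), 71--115.

\bibitem{CLT} A. Chambert-Loir and Yu. Tschinkel, {\em On the distribution of points of bounded height on equivariant compactifications of vector groups}, Invent. Math. {\bf 148} (2002), 421--452.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, {\em Bilinear forms with Kloosterman fractions}, Invent. Math. {\bf 128} (1997), 23--43.

\bibitem{FMT} J. Franke, Yu. Manin and Yu. Tschinkel, {\em Rational points of bounded height on Fano varieties}, Invent. Math. {\bf 95} (1989), 421--435.

\bibitem{GT} B. Green and T. Tao, {\em The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. {\bf 175} (2012), 465--540; Erratum, {\bf 179} (2014), 1175--1183.

\bibitem{Kn} F. Knop, {\em On the set of orbits for a Borel subgroup}, Comment. Math. Helv. {\bf 70} (1995), 285--309.

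\bibitem{LT} B. Lehmann and S. Tanimoto, {\em On the geometry of thin exceptional sets in Manin's conjecture}, Duke Math. J. {\bf 166} (2017), 2815--2869.

\bibitem{Pa} A. Pascadi, {\em Sums of Kloosterman fractions and applications}, arXiv:2611.34917.

\bibitem{peyre} E. Peyre, {\em Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. {\bf 79} (1995), 101--218.

\bibitem{PS} I. Piatetski-Shapiro, {\em Multiplicity one theorems}, Proc. Sympos. Pure Math. {\bf 33}, Part 1 (1979), 209--212.

\bibitem{Sh} J. Shalika, {\em The multiplicity one theorem for $\mathrm{GL}_n$}, Ann. of Math. {\bf 100} (1974), 171--193.

\bibitem{STT} J. Shalika, R. Takloo-Bighash and Yu. Tschinkel, {\em Rational points on compactifications of semi-simple groups}, J. Amer. Math. Soc. {\bf 20} (2007), 1135--1186.

\bibitem{ST} J. Shalika and Yu. Tschinkel, {\em Height zeta functions of equivariant compactifications of unipotent groups}, arXiv:1501.02399.

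\bibitem{TTT} R. Takloo-Bighash, S. Tanimoto and Yu. Tschinkel, {\em Manin's conjecture for equivariant compactifications of algebraic groups and homogeneous spaces}, arXiv:2612.37749.

\bibitem{TT} S. Tanimoto and Yu. Tschinkel, {\em Height zeta functions of equivariant compactifications of semi-direct products of algebraic groups}, arXiv:1104.0266.

\bibitem{W} V. Y. Wang, {\em Asymptotic growth of translation-dilation orbits}, arXiv:2309.07626.

\end{thebibliography}

\end{document}
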